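\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathfrak{f}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\arccot}{arccot}

\title{Sharp rates for the edge scaling limit of Dyson Brownian motion\\ at equilibrium with general $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\beta>0$, we drive equilibrium Dyson Brownian motions of all sizes $N$ by one family of Brownian motions and determine how fast the extremal particles approach the Airy$_\beta$ line ensemble. The error is of order exactly $N^{-1/3}$, and its leading term is an explicit Gaussian translation common to all particles. After removing this translation and the difference of the classical locations, the $i$th particle is within $N^{-2/3+\eps}i^{1/3}$ of its limit, for all $i\le N/2$ and for polynomially long times. We deduce that the deterministically recentered process converges in law at the faster rate $N^{-2/3+\eps}$. In particular, for every $\beta>0$ the largest particle of the Gaussian $\beta$-ensemble, suitably centered and scaled, is within $N^{-2/3+\eps}$ of the Tracy--Widom$_\beta$ law in total variation.
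\end{abstract}

\section{Introduction and main results}

Fix $\beta>0$ and independent two-sided standard Brownian motions $B_1,B_2,\dots$. Throughout we write
\[
h=N^{-1/3},\qquad \sigma=\sqrt{2/\beta},\qquad c_\beta=\frac1\beta-\frac12 .
\]
Dyson Brownian motion (DBM) with $N$ particles, viewed from its left edge, is the solution $x^{(N)}_1\le\dots\le x^{(N)}_N$ of
\begin{equation}\label{eq:dbm}
\dd x_i=\sigma\,\dd B_i+\sum_{j\ne i}\frac{\dd t}{x_i-x_j}+\Big(\frac1h-\frac{hx_i}{2}\Big)\dd t .
\end{equation}
Its invariant law is that of $(2N^{2/3}+N^{1/6}\mu_i)_{i\le N}$, where $\mu_1<\dots<\mu_N$ is the Gaussian $\beta$-ensemble, with density proportional to $\prod_{i<j}(\mu_j-\mu_i)^\beta\prod_i\e^{-\beta\mu_i^2/4}$. We work with the stationary solution, defined for all $t\in\rr$ (see Section \ref{sec:aux}). The same $B_i$ are used for every $N$.

For $\beta\ge1$, Landon \cite[Theorems 1.1 and 1.2]{L} proved that these systems converge as $N\to\infty$. He showed that, for some small $\mathfrak a>0$, the first $N^{\mathfrak a}$ particles stay within $N^{-\mathfrak a}$ of their limits for $|t|\le N^{\mathfrak a}$, with probability $1-O(N^{-\mathfrak a})$. We find the exact leading term of the error, for all $\beta>0$.

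Define the classical locations $\gamma_h(\alpha)$, $0\le\alpha\le N$, and their limits $\gamma_0(\alpha)$ by
\begin{equation}\label{eq:gamma}
\alpha=\frac1\pi\int_0^{\gamma_h(\alpha)}\sqrt{E(1-h^2E/4)}\,\dd E,\qquad \gamma_0(\alpha)=\Big(\frac{3\pi\alpha}{2}\Big)^{2/3}.
\end{equation}
For $s\ge0$ let
\[
g^h_i(s)=\frac{2h^{-1}\sinh(hs/2)\,\mathbf 1_{\{i\le N\}}}{\big(\gamma_h(i)+2h^{-2}(\cosh(hs/2)-1)\big)^2},\qquad g^0_i(s)=\frac{s}{(\gamma_0(i)+s^2/4)^2},
\]
and introduce the centered stationary Gaussian process
\[
Z_N(t)=\sigma\sum_{i\ge1}\int_{-\infty}^t\big(g_i^h-g_i^0\big)(t-u)\,\dd B_i(u).
\]

\begin{thm}\label{thm:main}
Let $\beta>0$. Almost surely, for every $i$, the path $x_i^{(N)}$ converges locally uniformly as $N\to\infty$ to a continuous path $\lambda_i$. For all $\eps,D>0$ and $N\ge N_0(\beta,\eps,D)$, with probability at least $1-N^{-D}$,
\begin{equation}\label{eq:main}
\Big|x_i^{(N)}(t)-\lambda_i(t)-\big(\gamma_h(i)-\gamma_0(i)\big)-c_\beta N^{-1/3}-Z_N(t)\Big|\le N^{-2/3+\eps}\,i^{1/3}
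\end{equation}
for all $1\le i\le N/2$ and all $|t|\le N^D$.
\end{thm}

The reflected limit $\{-\lambda_i\}$ is the Airy$_\beta$ line ensemble \cite[Definition 1.1]{HZ}, and $-\lambda_1(0)$ has the Tracy--Widom$_\beta$ law \cite{RRV}. Theorem \ref{thm:main} shows that the best rate in Landon's estimate is $N^{-1/3}$.

\begin{thm}\label{thm:sharp}
Let $\beta>0$. For all $\eps,D>0$ and large $N$,
\[
\pp\Big[\sup_{i\le N^{1/4}}\ \sup_{|t|\le N^D}|x_i^{(N)}(t)-\lambda_i(t)|>N^{-1/3+\eps}\Big]\le N^{-D}.
\]
There is an absolute constant $\mathfrak v>0$ such that, for fixed $t$ and $i=o(N^{1/4})$, the variable $N^{1/3}(x_i^{(N)}(t)-\lambda_i(t))$ converges in distribution to a Gaussian with mean $c_\beta$ and variance $\mathfrak v/\beta$.
\end{thm}

The exponent $1/4$ is also sharp, since $\gamma_h(i)-\gamma_0(i)\asymp i^{4/3}N^{-2/3}$ for $i=o(N)$.

The translation $Z_N$ is almost independent of the extremal particles, so its effect on their law is of second order. This gives a faster rate in distribution. Let $\mathcal X_k=C([-k,k];\rr^k)$ with the supremum norm, and consider its random elements
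\[
X^{(N)}=\big(x_i^{(N)}(t)-c_\beta N^{-1/3}\big)_{i\le k,\,|t|\le k},\qquad X^{(\infty)}=\big(\lambda_i(t)\big)_{i\le k,\,|t|\le k}.
\]
Let $d_{\rm BL}(X,X')$ be the supremum of $|\ee F(X)-\ee F(X')|$ over $1$-Lipschitz $F:\mathcal X_k\to[-1,1]$, and let $d_{\rm TV}$ be the total variation distance between laws.

\begin{thm}\label{thm:law}
Let $\beta>0$, $0<\delta\le10^{-3}$ and $k=\lfloor N^\delta\rfloor$. For large $N$,
\begin{gather*}
N^{-2/3}\le d_{\rm BL}\big(X^{(N)},X^{(\infty)}\big)\le N^{-2/3+110\delta},\\
\max_{i\le k}d_{\rm TV}\big(X_i^{(N)}(0),\lambda_i(0)\big)\le N^{-2/3+110\delta}.
\end{gather*}
In particular, for every $\eps>0$ and large $N$, the largest particle of the Gaussian $\beta$-ensemble satisfies
\begin{equation}\label{eq:tw}
d_{\rm TV}\Big(N^{1/6}(\mu_N-2\sqrt N)+c_\beta N^{-1/3},\ \mathrm{TW}_\beta\Big)\le N^{-2/3+\eps}.
\end{equation}
\end{thm}

The lower bound holds whatever centering is used, but it involves a growing number of curves. We do not prove a lower bound in \eqref{eq:tw} for general $\beta$, and we do not remove the factors $N^\eps$.

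\subsection{Relation to other work}

After \cite{L}, convergence in distribution to the Airy$_\beta$ line ensemble was proved for all $\beta>0$ by Gorin--Xu--Zhang \cite{GXZ} and Huang--Zhang \cite{HZ}. It was extended to non-stationary systems by Huang--Xu--Xu \cite{HXX}. These convergence theorems are qualitative, and to our knowledge the estimate of \cite{L} had not been improved.

More is known at a fixed time. For general $\beta$, the tridiagonal model gives couplings with error $N^{-1/6+\eps}$ for the characteristic polynomial (Lambert--Paquette \cite{LP}) and of order $N^{-1/6}$ for the resolvent in Hilbert--Schmidt norm (Kwak \cite{Kw}). The rate $N^{-2/3}$ was known where exact formulas exist. Johnstone--Ma \cite{JM} obtained it for the distribution function of the largest eigenvalue when $\beta=1,2$, and Bornemann \cite{Bo} gave expansions in powers of $N^{-2/3}$ for $\beta=1,2,4$. Forrester--Trinh \cite{FT} obtained it for the one-point density when $\beta$ is an even integer, and identified the centering used in \eqref{eq:tw}; see also \cite{FRS}. Theorem \ref{thm:law} gives this exponent for every $\beta>0$, and for the process as well as its marginals.

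The closest result in method is the edge homogenization theorem of Landon--Xian \cite{LX}. It gives an optimal-order description of the difference of two coupled DBMs of the same size, started from generalized Wigner matrices. In our problem the sizes differ, so the two systems solve different equations and have different equilibrium densities. In addition, particles collide when $\beta<1$.

Several ideas in the proof come from earlier work. The coupling by common noise is due to Bourgade--Erd\H os--Yau--Yin \cite{BEYY}, and was applied to systems of different sizes in \cite{CEKS,L}. We study the logarithm of the characteristic polynomial along characteristics, following the treatment of related observables in \cite{HL,AH,B}. Regularizing the interaction at a scale $\eta$ to obtain a contraction from a maximum principle is an idea of Bourgade--Yau \cite{BY}, used for coupled DBMs in \cite{B}. We use it in an integrated form, which rewrites \eqref{eq:dbm} exactly as a short-range system in a confining field. We then apply It\^o's formula to the amount by which one system exceeds a smooth deformation of the other. This needs no level repulsion estimate and is unaffected by collisions. The device of cutting the system at a large gap for a short time, used in Section \ref{sec:law}, appears in \cite{HZ}.

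\subsection{Organization of the paper}

Section \ref{sec:aux} contains the known results we use and some elementary estimates. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Section \ref{sec:conv}, and Theorem \ref{thm:law} in Section \ref{sec:law}. Two appendices contain the estimates on $Z_N$ and a continuity estimate in time.

\section{Auxiliary results}\label{sec:aux}

An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, its probability is at least $1-N^{-D}$ for large $N$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le N^\eps Y$ w.o.p.\ for every $\eps>0$, uniformly in indices and spectral parameters. Constants $c,C>0$ do not depend on $N$. We use the abbreviations
\[
v=v(\alpha)=(3\pi\alpha/2)^{1/3},\qquad v_i=v(i),\qquad\text{so that}\quad\gamma_0=v^2,\quad \dd\alpha=\tfrac2\pi v^2\,\dd v.
\]

By C\'epa--L\'epingle \cite[Section 3]{CL}, for every $\beta>0$ and every ordered initial condition, \eqref{eq:dbm} has a unique ordered strong solution, and each $|x_i-x_j|^{-1}$ is locally integrable in time. In particular the particles are distinct at almost every time. The invariance of the Gaussian $\beta$-ensemble is standard; see \cite[Section 1.2]{HZ}.

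\begin{lem}\label{lem:contr}
Let $x$ solve \eqref{eq:dbm}, and let $x'$ solve it with additional locally integrable drifts $b_i(t)\,\dd t$. Put $w=x'-x$. For $t\ge s$,
\[
\|w(t)\|_\infty\le\|w(s)\|_\infty+\int_s^t\|b(u)\|_\infty\,\dd u .
\]
If $b=0$, then also $\|w(t)\|_2\le \e^{-h(t-s)/2}\|w(s)\|_2$.
\end{lem}

\begin{proof}
The function $w$ is absolutely continuous, and for almost every $t$,
\[
\dot w_i=\sum_{j\neq i}\frac{w_j-w_i}{(x_i-x_j)(x_i'-x_j')}-\frac h2w_i+b_i .
\]
The denominators are positive and symmetric in $i,j$. For the first claim, evaluate this at an index maximizing $|w_i|$. For the second, multiply by $w_i$ and sum.
\end{proof}

Hence solutions started at time $-T$, from equilibrium or from a fixed configuration, converge as $T\to\infty$ to a common limit. This is the stationary solution $x^{(N)}$. It is a function of the past increments of the $B_i$ and commutes with time shifts, so all the processes $x^{(N)}$ and $Z_N$ are jointly stationary. In \cite{L} the system is instead started from equilibrium at time $-N$. For $t\ge-N/2$ that solution is w.o.p.\ within $\e^{-N^{1/2}}$ of ours, so our results apply to it on this range.

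We use the rigidity theorem of Bourgade--Erd\H os--Yau \cite[Theorem 2.4]{BEY}; see also \cite{BMP}.

\begin{thm}\label{thm:rig}
For every $\beta>0$ and fixed $t$, we have $|x_i^{(N)}(t)-\gamma_h(i)|\prec\min\{i,N+1-i\}^{-1/3}$.
\end{thm}

The next two lemmas are proved in the appendices.

\begin{lem}\label{lem:ker}
Let $s\ge0$, $i\ge1$ and $R=s+v_i$. For complex $s'$ with $|s'-s|\le c\min\{R,1/h\}$ and $j=0,1,2$,
\begin{equation}\label{eq:ker1}
|g_i^h(s')|\le CR^{-3},\qquad |\partial^j(g_i^h-g_i^0)(s')|\le CR^{-3-j}\min\{1,h^2R^2\}.
\end{equation}
Moreover,
\begin{equation}\label{eq:ker2}
|g_i^h(s)-g_i^0(s)|\le \frac{Ch^2s}{R^2},\qquad \int_0^\infty\sup_i|g_i^h(s)-g_i^0(s)|\,\dd s\le Ch^2\log N .
\end{equation}
The process $Z_N$ has a $C^1$ version, and for every $D$,
\[
\sup_{|t|\le N^D}|Z_N(t)|\prec h,\qquad\sup_{|t|\le N^D}|\dot Z_N(t)|\prec h^2 .
\]
Finally, $h^{-2}\,\ee Z_N(0)^2\to\mathfrak v/\beta$ for an absolute constant $\mathfrak v\in(0,\infty)$.
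\end{lem}

\begin{lem}\label{lem:cont}
Fix $A\ge5$ and $D>0$. With overwhelming probability, $\|x^{(N)}(t)-x^{(N)}(t')\|_\infty\le N^{-A/5}$ whenever $|t|\le N^D$ and $|t-t'|\le2N^{-A}$.
\end{lem}

By stationarity, a union bound over a fine grid, and these two lemmas, the fixed-time estimates below hold simultaneously for all $|t|\le N^D$. The same is true of Theorem \ref{thm:rig}. We use this without further comment.

\section{Convergence calculations}\label{sec:conv}

Let $N\le M\le2N$ and $h'=M^{-1/3}$. All estimates in this section are uniform in $M$. Define
\[
S(t)=c_\beta(h-h')+Z_N(t)-Z_M(t),\qquad x_i=x_i^{(N)}-S,\qquad y_i=x_i^{(M)} .
\]
Then $x$ solves \eqref{eq:dbm} with the additional drift $\ff=-\dot S-hS/2$, the same for every particle. By Lemma \ref{lem:ker},
\begin{equation}\label{eq:S}
|S|\prec h,\qquad|\ff|\prec h^2 .
\end{equation}
In particular Theorem \ref{thm:rig} also holds for $x$. Set
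\[
u_i=\big(x_i-\gamma_h(i)\big)-\big(y_i-\gamma_{h'}(i)\big).
\]
This section is devoted to the following estimate.

\begin{thm}\label{thm:two}
We have $|u_i(t)|\prec h^2i^{1/3}$ for $i\le N/2$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sharp}]
Put $\Xi^{(N)}_i=x_i^{(N)}-\gamma_h(i)-c_\beta h-Z_N$, so that $u_i=\Xi_i^{(N)}-\Xi_i^{(M)}$. Let $\eps<1/2$. By Theorem \ref{thm:two} and a union bound, w.o.p.\ we have
\[
|\Xi_i^{(n)}(t)-\Xi_i^{(n')}(t)|\le n^{-2/3+\eps/2}\,i^{1/3}
\]
for all $n\ge N$, $n\le n'\le2n$, $i\le n/2$ and $|t|\le n^D$. Summing over dyadic scales shows that $\Xi_i^{(N)}$ is almost surely Cauchy, locally uniformly in $t$. Call its limit $\lambda_i-\gamma_0(i)$. The same sum gives \eqref{eq:main}. By Lemma \ref{lem:ker} and the Borel--Cantelli lemma, $Z_N\to0$ locally uniformly almost surely, and so $x_i^{(N)}\to\lambda_i$.

Theorem \ref{thm:sharp} follows from \eqref{eq:main}, Lemma \ref{lem:ker}, and the bound $|\gamma_h(i)-\gamma_0(i)|\le Ch^2i^{4/3}$ given by \eqref{eq:Gamma} below.
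\end{proof}

We prove Theorem \ref{thm:two} by iteration. Fix $0<\delta\le10^{-3}$ and let $L=N^\delta$. For $1\le\Lambda\le N$ consider the statement
\begin{equation}\label{eq:H}\tag{$H_\Lambda$}
|u_i(t)|\prec\Lambda h^2(v_i+L^3),\qquad i\le N/2 .
\end{equation}
We will show that $(H_\Lambda)$ implies $(H_{\Lambda/L})$ as long as $\Lambda\ge L^7$.

\subsection{Quantiles}

Let $z_h(w)=2h^{-2}(1-\cos hw)$. Substituting $E=z_h(\theta)$ in \eqref{eq:gamma} gives $\gamma_h(\alpha)=z_h(\theta_h(v))$. Here $\theta_h(v)=h^{-1}\theta_1(hv)$, and $\theta_1(v)\in[0,\pi]$ solves $\frac32(\theta_1-\sin\theta_1\cos\theta_1)=v^3$. Near $0$ the function $\theta_1$ is odd and analytic, with $\theta_1(v)=v+v^3/15+O(v^5)$. On its whole domain, $\theta_1'=v^2/\sin^2\theta_1\ge c$. It follows that $\gamma_h(\alpha)\asymp v^2$ and
\begin{equation}\label{eq:Gamma}
\gamma_h(\alpha)=h^{-2}\Gamma(h^2v^2),\qquad\Gamma(s)=s+s^2/20+O(s^3),
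\end{equation}
where $\Gamma$ is analytic near $0$.

Let $c_0>0$ be a small absolute constant. By \eqref{eq:Gamma}, the map defined by $\Phi(\gamma_{h'}(\alpha))=\gamma_h(\alpha)$ extends analytically to the disc $|z|\le4c_0^2h^{-2}$. It is real on the real axis, and
\begin{equation}\label{eq:Phi}
\Phi(0)=0,\qquad\Phi'(0)=1,\qquad|\Phi''|\le Ch^2,\qquad|\Phi'-1|\le1/4 .
\end{equation}

For $\zeta=q+\ii p$ with $0\le q\le c_0/h$ and $p>0$, define
\[
\zeta_h=\theta_h(q)+\ii p,\qquad d_h=d_h(\alpha,\zeta)=\gamma_h(\alpha)-z_h(\zeta_h),\qquad \ell_\pm=|v\pm\zeta| .
\]
Note that $\ell_+\asymp v+|\zeta|$ and $\ell_-\asymp p+|v-q|$. We will observe the system $x$ at the spectral parameter $z_h(\zeta_h)$, and the system $y$ at $z_{h'}(\zeta_{h'})$.

\begin{lem}\label{lem:geo}
We have $|d_h|\ge c\,\ell_+\ell_-$ for all $\alpha\le N$. If $|\zeta|\le c_0/h$, then $\Im d_h=-2pq\,(1+O(h^2|\zeta|^2))$. If $\ell_+\le c_0/h$, then
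\begin{equation}\label{eq:dh}
d_h=(v^2-\zeta^2)\big(1+O(h^2\ell_+^2)\big).
\end{equation}
The same statements hold for $d_{h'}$ and $\alpha\le M$.
\end{lem}

\begin{proof}
With $\theta=\theta_h(v)$,
\[
d_h=\frac4{h^2}\sin\frac{h(\theta+\zeta_h)}2\,\sin\frac{h(\theta-\zeta_h)}2,\qquad \Im d_h=-\frac2{h^2}\sin(h\theta_h(q))\sinh(hp).
\]
The lower bound follows from $\theta_h'\ge c$ and from $|\sin w|\ge c|w|$ for $|\Re w|\le3\pi/4$. The other claims follow by Taylor expansion, since $\theta_h(v)\pm\theta_h(q)=(v\pm q)(1+O(h^2\ell_+^2))$.
\end{proof}

\subsection{A priori estimates}

For $\Im z>0$ define, with the principal logarithm,
\[
U^x_t(z)=-\sum_{i=1}^N\log(x_i(t)-z)+\int_0^N\log(\gamma_h(\alpha)-z)\,\dd\alpha .
\]
Let $\xi^x(\alpha)=x_{\lceil\alpha\rceil}-\gamma_h(\alpha)$. For $j=1,2$ let $\varphi^x_j(\alpha)=(d_h+\xi^x)^{-j}-d_h^{-j}$, extended by zero to $\alpha>N$. At $z=z_h(\zeta_h)$ we then have
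\[
U^x=-\int_0^N\log(1+\xi^x/d_h)\,\dd\alpha,\qquad\partial_z^jU^x=\int\varphi_j^x\,\dd\alpha .
\]
Define $U^y,\xi^y,\varphi_j^y$ in the same way using $M$ and $h'$.

\begin{lem}\label{lem:apriori}
Let $1\le q\le c_0/h$ and $p|\zeta|^2\ge L$. Evaluate $U^x$ at $z_h(\zeta_h)$ and $U^y$ at $z_{h'}(\zeta_{h'})$. Each of them satisfies
\begin{equation}\label{eq:U}
|U|\prec1,\qquad|\partial_zU|\prec\frac1{p|\zeta|}.
\end{equation}
If \eqref{eq:H} holds and $A=\Lambda h^2(1+L^3/|\zeta|)$, then
\begin{equation}\label{eq:Udiff}
|\partial_zU^x-\partial_zU^y|\prec\frac{A|\zeta|}p,\qquad|\partial_z^2U^x-\partial_z^2U^y|\prec\frac A{p^2},\qquad\sum_i|\varphi_1^x(i)-\varphi_1^y(i)|^2\prec\frac{A^2}{p^3}.
\end{equation}
These bounds hold simultaneously for all such $\zeta$.
\end{lem}

\begin{proof}
By rigidity, $|\xi^x|,|\xi^y|\prec r$, where
\[
r=r(\alpha)=(1+\alpha)^{-1/3}+(1+|N-\alpha|)^{-1/3}+(1+|M-\alpha|)^{-1/3}.
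\]
If $v\ge|\zeta|/2$ then $\ell_-v^2\ge L/4$. Otherwise $\ell_-\ge|\zeta|/2\ge L^{1/3}/2$. In both cases $\ell_-(1+v)^2\ge cL^{1/3}$. Also $\ell_\pm\ge c/h$ when $\alpha\ge N/2$. Therefore $r\le CL^{-1/3}\ell_+\ell_-$. Moreover $r$ and $\ell_\pm$ vary by bounded factors on each interval $[i-1,i]$, so sums over $i$ can be compared with integrals over $\alpha$.

Lemma \ref{lem:geo} now gives the first of the two bounds
\begin{equation}\label{eq:phi}
|\varphi_j^x|+|\varphi_j^y|\prec\frac r{(\ell_+\ell_-)^{j+1}},\qquad|\varphi_j^x-\varphi_j^y|\prec\frac{A\ell_+^2\,r}{(\ell_+\ell_-)^{j+1}} .
\end{equation}
When $\ell_+\ge c_0/h$ the second follows from the first, since $A\ell_+^2\ge c$. When $\ell_+\le c_0/h$, we obtain from \eqref{eq:H}, \eqref{eq:Gamma} and \eqref{eq:dh} that
\[
|\xi^x-\xi^y|\prec\Lambda h^2(v+L^3)\le CA\ell_+\le CA\ell_+^2r,\qquad|d_h-d_{h'}|\le Ch^2\ell_+^2\cdot\ell_+\ell_- .
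\]
The derivatives of $(d+\xi)^{-j}-d^{-j}$ in $\xi$ and in $d$ are $O(|d|^{-j-1})$ and $O(|\xi||d|^{-j-2})$. This gives the second bound in this case too.

It remains to integrate over $0<\alpha\le M$. We claim that
\begin{gather*}
\int\frac{r\,\dd\alpha}{\ell_+\ell_-}\le C\log N,\qquad\int\frac{r\,\dd\alpha}{\ell_+^2\ell_-^2}\le\frac C{p|\zeta|},\qquad\int\frac{r\,\dd\alpha}{\ell_-^2}\le\frac{C|\zeta|\log N}p,\\
\int\frac{r\,\dd\alpha}{\ell_+\ell_-^3}\le\frac C{p^2},\qquad\int\frac{r^2\,\dd\alpha}{\ell_-^4}\le\frac C{p^3}.
\end{gather*}
On $\alpha\le N/2$, use $r\,\dd\alpha\le Cv\,\dd v$, $r^2\,\dd\alpha\le C\,\dd v$, $\ell_-\asymp p+|v-q|$ and $p\ge h^2$. On $\alpha\ge N/2$, use $\ell_\pm\asymp p+1/h$, $\int r\,\dd\alpha\le Ch^{-2}$ and $\int r^2\,\dd\alpha\le Ch^{-1}$. These five integrals give the five bounds of the lemma, in order.
\end{proof}

\subsection{Comparison along characteristics}

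The shift $S$ is chosen so that the leading terms cancel in the next estimate.

\begin{prop}\label{prop:char}
Assume \eqref{eq:H}. Simultaneously for all $\zeta$ with $q\ge1$, $p|\zeta|^2\ge L$ and $|\zeta|\le1/(hL)$,
\[
\big|\Im U_t^x(z_h(\zeta_h))-\Im U_t^y(z_{h'}(\zeta_{h'}))\big|\prec h^2|\zeta|^2+\frac{\Lambda h^2(|\zeta|+L^3)}{p|\zeta|}.
\]
\end{prop}

\begin{proof}
The left side is $N^C$-Lipschitz in $\zeta$, so it suffices to treat a fixed $\zeta$.

\emph{Step 1: an exact formula.} The function $m_h(z)=\int_0^N(\gamma_h(\alpha)-z)^{-1}\dd\alpha$ is a rescaled semicircle Stieltjes transform. It satisfies $m_h^2+(hz-2/h)m_h+h^{-2}=0$ and $m_h(z_h(w))=h^{-1}\e^{\ii hw}$. Put
\[
Y_h(z)=m_h(z)+\frac{hz}2-\frac1h=\ii\sqrt{z(1-h^2z/4)},\qquad\text{so that}\qquad Y_h(z_h(w))=\frac\ii2z_h'(w).
\]
Let $m=\sum_i(x_i-z)^{-1}=m_h+\partial_zU^x$. By It\^o's formula and symmetrization of the interaction, the drift of $U^x_t(z)$ is
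\[
\tfrac12m^2+\Big(\frac{hz}2-\frac1h\Big)m+\frac1{2h^2}+c_\beta\partial_zm-\ff m .
\]
Subtracting half of the equation for $m_h$ gives
\[
\dd U^x=-\sigma\sum_i\frac{\dd B_i}{x_i-z}+\Big(Y_h\,\partial_zU^x+\tfrac12(\partial_zU^x)^2+c_\beta\partial_zm-\ff m\Big)\dd t .
\]
At time $u=t-s$ we evaluate this at $z(u)=z_h(\zeta_h+\ii s/2)$, the point associated with $\zeta+\ii s/2$. Since $\dot z=-Y_h(z)$, the transport term cancels. As $s\to\infty$, $\Im z(u)$ grows exponentially, and so $U^x_u(z(u))\to0$ in probability. The terms containing $m_h$ can be integrated exactly:
\[
\int_{-\infty}^tm_h'(z(u))\,\dd u=-\log(1-\e^{2\ii h\zeta_h}),\qquad-\int_{-\infty}^t\ff(u)\,m_h(z(u))\,\dd u=\frac{\e^{\ii h\zeta_h}}hS(t).
\]
Consequently,
\begin{equation}\label{eq:exact}
U_t^x(z_h(\zeta_h))=-\sigma\sum_{i\le N}\int_{-\infty}^t\frac{\dd B_i(u)}{d_h(i,\zeta+\ii s/2)}-c_\beta\log(1-\e^{2\ii h\zeta_h})+\frac{\e^{\ii h\zeta_h}}hS(t)+\mathcal R^x,
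\end{equation}
where, with all integrands evaluated at $(u,z(u))$,
\[
\mathcal R^x=-\sigma\sum_i\int_{-\infty}^t\varphi_1^x(i)\,\dd B_i+\int_{-\infty}^t\Big(\tfrac12(\partial_zU^x)^2+c_\beta\partial_z^2U^x-\ff\,\partial_zU^x\Big)\dd u .
\]
The same formula holds for $y$, with $h'$ in place of $h$ and with $S=\ff=0$.

\emph{Step 2: the remainders.} For $s\ge N$ the spectral parameters have imaginary part at least $c\,\e^{h's/2}$. This range therefore contributes less than any power of $N$ in $L^2(\pp)$. For $s\le N$, apply Lemma \ref{lem:apriori} at $\zeta+\ii s/2$, and note that the quantity $A$ there decreases in $s$. Together with \eqref{eq:S}, the lemma shows that the drift of $\mathcal R^x-\mathcal R^y$ is $O_\prec(A(p+s)^{-2})$. The quadratic variation of its martingale part has density $O_\prec(A^2(p+s)^{-3})$. By the exponential martingale inequality,
\[
|\mathcal R^x-\mathcal R^y|\prec A/p .
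\]
This is the second term in the claimed bound.

\emph{Step 3: the Gaussian terms.} Let $\Delta_i=g_i^h-g_i^{h'}$, which obeys the bounds on $g_i^h-g_i^0$ in Lemma \ref{lem:ker}. With the convention $1/d_h=0$ for $i>N$, and likewise for $h'$, set
\[
\mathcal K_i(s)=\Im\Big(\frac1{d_h}-\frac1{d_{h'}}\Big)(i,\zeta+\ii s/2)-q\,\Delta_i(s).
\]
We claim that
\begin{equation}\label{eq:K}
\sum_i\int_0^\infty\mathcal K_i(s)^2\,\dd s\le Ch^4|\zeta|^4\log N .
\end{equation}

Let $C_1$ be a large constant, and suppose first that $s\le C_1|\zeta|$. Write $p_s=p+s/2$, and evaluate $\ell_\pm$ at $\zeta+\ii s/2$. Since $\Im(1/d)=-\Im d/|d|^2$, Lemma \ref{lem:geo} bounds the first term of $\mathcal K_i$ by $Ch^2p_sq/\ell_-^2$. (When $\ell_+\ge c_0/h$, bound the two systems separately.) We have $\sum_i\ell_-^{-4}\le C|\zeta|^2p_s^{-3}$, so the sum of squares is at most $Ch^4|\zeta|^4/p_s$. By \eqref{eq:ker2}, $\sum_i\Delta_i(s)^2\le Ch^4s$. Integration in $s$ gives \eqref{eq:K} on this range.

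Now let $s\ge C_1|\zeta|$. The function $w\mapsto(\gamma_h(i)-z_h(w+\ii s/2))^{-1}$ is real at $w=0$ and has derivative $\ii g_i^h(s-2\ii w)$. With $R=s+v_i$, the bounds \eqref{eq:ker1} and $|\zeta_h-\zeta|\le Ch^2|\zeta|^3$ give
\[
\Im\frac1{d_h(i,\zeta+\ii s/2)}=\Re\int_0^{\zeta}g_i^h(s-2\ii w)\,\dd w+O(h^2|\zeta|^3R^{-3}).
\]
Subtract the same identity for $h'$ and use \eqref{eq:ker1} with $j=1$. This yields
\[
|\mathcal K_i(s)|\le C|\zeta|^2R^{-4}\min\{1,h^2R^2\}+Ch^2|\zeta|^3R^{-3}.
\]
The image of the measure $\sum_i\dd s$ under $(i,s)\mapsto R$ is at most $CR^3\,\dd R$. Integrating the square over $R\ge|\zeta|$ completes the proof of \eqref{eq:K}.

By \eqref{eq:K}, the imaginary parts of the stochastic integrals in \eqref{eq:exact} for $x$ and $y$ differ by
\[
-q\,(Z_N(t)-Z_M(t))+O_\prec(h^2|\zeta|^2).
\]

\emph{Step 4: cancellation.} Since $1-\e^{2\ii hw}=-2\ii\e^{\ii hw}\sin hw$, we have
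\[
\Im\log(1-\e^{2\ii h\zeta_h})=\arg\zeta-\frac\pi2+hq+O(h^2|\zeta|^2).
\]
By \eqref{eq:S}, $\Im(h^{-1}\e^{\ii h\zeta_h})\,S=qS+O_\prec(h^2|\zeta|^2)$. The main terms in the difference of the two imaginary parts therefore add up to
\[
q\big(S-c_\beta(h-h')-Z_N+Z_M\big)=0.\qedhere
\]
\end{proof}

\subsection{Short-range form of the dynamics}

For $\eta>0$ define the odd function
\[
K(a)=\frac1a-\frac1\eta\arctan\frac\eta a,\qquad K'(a)=-\frac{\eta^2}{a^2(a^2+\eta^2)}.
\]
On $(0,\infty)$, both $K(a)$ and $aK(a)$ are positive and decreasing, and
\begin{equation}\label{eq:Kbd}
K(a)+a|K'(a)|\le C\min\{a^{-1},\eta^2a^{-3}\}.
\end{equation}
Let $\arccot$ take values in $(0,\pi)$, and put $\mathcal Y_h(z)=\int_0^zY_h$. Define
\begin{equation}\label{eq:Theta}
\Theta^x(E)=\sum_j\arccot\frac{x_j-E}\eta-\eta\Big(\frac1h-\frac{hE}2\Big)=\Im(\mathcal Y_h+U^x)(E+\ii\eta),
\end{equation}
and define $\Theta^y$ in the same way. For distinct ordered particles,
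\[
\sum_{j\ne i}\arctan\frac\eta{x_i-x_j}=\pi\big(i-\tfrac12\big)-\sum_j\arccot\frac{x_j-x_i}\eta .
\]
The equation for $x$ is therefore exactly
\begin{equation}\label{eq:short}
\dd x_i=\sigma\,\dd B_i+\Big(\sum_{j\ne i}K(x_i-x_j)+\frac{\pi(i-\frac12)-\Theta^x(x_i)}\eta+\ff\Big)\dd t .
\end{equation}
The same equation holds for $y$, without $\ff$.

By \eqref{eq:gamma}, $\mathcal Y_h(\gamma_h(\alpha))=\ii\pi\alpha$. Analytic continuation gives $\mathcal Y_h\circ\Phi=\mathcal Y_{h'}$ in the upper half of the disc on which \eqref{eq:Phi} holds.

\subsection{Barrier estimate}

\begin{prop}\label{prop:bar}
If $\Lambda\ge L^7$, then $(H_\Lambda)$ implies $(H_{\Lambda/L})$.
\end{prop}

\begin{proof}
Fix $i_*\le N/2$, and set
\[
\rho=v_{i_*}+L^3,\qquad W=\Lambda h^2\rho,\qquad\eta=\frac{L^5}\rho,\qquad\kappa=\frac W{L^2\eta},\qquad b_0=\frac WL .
\]
We must show that $|u_{i_*}(0)|\prec b_0$. This follows from rigidity if $W\ge L/v_{i_*}$. We may thus assume that $W\le L/v_{i_*}\le CL^4/\rho$. Then
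\begin{equation}\label{eq:kappa}
h^2\rho^2\le\kappa\le CL^{-3},\qquad\kappa\eta=b_0/L .
\end{equation}

\emph{Step 1: the window.} Write $\gamma_j=\gamma_{h'}(j)$, and let $n$ be the largest index with $v_n\le c_0/h$. By rigidity and \eqref{eq:Phi},
\begin{equation}\label{eq:uPhi}
x_j-\Phi(y_j)=u_j+O_\prec(h^2v_j),\qquad j\le n .
\end{equation}
Let
\[
J=\{i\le n:|\gamma_i-\gamma_{i_*}|\le L^3\eta\},\qquad\nu_i=v_i+\sqrt\eta .
\]
Note that $i_*\in J$ by \eqref{eq:kappa}, and that $L^3\eta\le\rho^2/L$. If $v_{i_*}\ge L^3$, then $v_i\asymp\rho$ on $J$. Otherwise $\rho\asymp L^3$ and $\eta\asymp L^2$. In both cases
\begin{equation}\label{eq:nu}
cL\le\nu_i\le C\rho,\qquad\eta v_i\ge cL^2,\qquad i\in J .
\end{equation}
Considering $v_j\ge v_i/2$ and $v_j<v_i/2$ separately, we find that $v_j^{-1}\le CL^{-2}(\eta+|\gamma_j-\gamma_i|)$ for $i\in J$ and $j\le n$. Rigidity then gives, w.o.p.\ and for such $i,j$,
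\begin{equation}\label{eq:loc}
|x_j-\gamma_h(j)|+|y_j-\gamma_j|\le L^{-1}(\eta+|\gamma_j-\gamma_i|).
\end{equation}
Hence, for $s\ge\eta$, at most $Cs(v_i+\sqrt s)$ indices $j\le n$ satisfy $|y_j-y_i|\le s$. It follows that, for $i\in J$,
\begin{equation}\label{eq:count}
\#\{j\le n:|y_j-y_i|\le\eta\}\le C\eta\nu_i,\qquad\sum_{j\le n:\,|y_j-y_i|>\eta}\frac1{(y_j-y_i)^2}\le\frac{C\nu_i}\eta .
\end{equation}
Also, w.o.p., in each system the particles with index $j>n$ are at distance at least $ch^{-2}$ from those with index in $J$.

Define the barrier
\[
b(E)=b_0+\kappa\sqrt{\eta^2+(E-\gamma_{i_*})^2}.
\]
For $j\le n$ outside $J$, put $e_j=|\gamma_j-\gamma_{i_*}|>L^3\eta$. By \eqref{eq:uPhi} and \eqref{eq:H},
\[
|x_j-\Phi(y_j)|\prec\Lambda h^2(v_j+L^3)\le CW(1+e_j/\rho^2)\le C\kappa e_j/L .
\]
On the other hand $b(y_j)\ge c\kappa e_j$ by \eqref{eq:loc}. So w.o.p.
\begin{equation}\label{eq:outside}
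|x_j-\Phi(y_j)|\le b(y_j),\qquad j\le n,\ j\notin J .
\end{equation}

\emph{Step 2: the confining fields.} We claim that w.o.p., for all $i\in J$,
\begin{align}
\partial_E\Theta^x(E)&\ge c\nu_i\qquad\text{whenever }|E-\gamma_h(i)|\le\eta,\label{eq:Ta}\\
|\Theta^y(y_i)-\pi(i-\tfrac12)|&\le C\eta\nu_i,\label{eq:Tb}\\
|\Theta^x(\Phi(y_i))-\Theta^y(y_i)|&\le L^{-1/2}\nu_ib_0 .\label{eq:Tc}
\end{align}
Any $z$ with $|z-\gamma_h(i)|\le3\eta$ and $\Im z\ge\eta/2$ has $|z|\asymp\nu_i^2$ and $\arg z\le\pi-c$. It can thus be written as $z_h(\zeta_h)$ with $q\asymp|\zeta|\asymp\nu_i$ and $p|\zeta|\asymp\eta$. By \eqref{eq:kappa} and \eqref{eq:nu}, this $\zeta$ satisfies the assumptions of Lemma \ref{lem:apriori} and Proposition \ref{prop:char}. At such $z$,
\[
\Im Y_h\asymp|Y_h|\asymp\nu_i,\qquad|U^x|\prec1,\qquad|\partial_zU^x|\prec\eta^{-1}\le C\nu_iL^{-2}.
\]
The same holds for the system $y$ near $\gamma_i$. Now \eqref{eq:Ta} and \eqref{eq:Tb} follow from \eqref{eq:Theta} and $\Im\mathcal Y_{h'}(\gamma_i)=\pi i$.

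For \eqref{eq:Tc}, write $z=y_i+\ii\eta=z_{h'}(\zeta_{h'})$. Each of the three points $\Phi(y_i)+\ii\eta$, $\Phi(z)$ and $z_h(\zeta_h)$ equals
\[
\gamma_h(i)+z-\gamma_i+O(h^2\nu_i^2\eta).
\]
For the first two this follows from \eqref{eq:Phi}, and for the third from \eqref{eq:dh} with $\alpha=i$. In \eqref{eq:Theta}, move the argument of $\mathcal Y_h$ to $\Phi(z)$ and the argument of $U^x$ to $z_h(\zeta_h)$. Using $\mathcal Y_h\circ\Phi=\mathcal Y_{h'}$ and Proposition \ref{prop:char}, we get
\[
|\Theta^x(\Phi(y_i))-\Theta^y(y_i)|\prec h^2\nu_i^3\eta+h^2\nu_i^2+\frac W\eta\le\frac{C\nu_ib_0}L .
\]
The last inequality uses \eqref{eq:kappa} and \eqref{eq:nu}. This proves \eqref{eq:Tc}.

\emph{Step 3: It\^o's formula.} Let $\tau$ be the first time $t\ge-N$ at which one of the w.o.p.\ statements of Steps 1 and 2, or the bound $|\ff|\le\kappa$, fails. Since $\kappa\ge L^6h^2$, we have $\tau\ge0$ w.o.p. We work before time $\tau$. Put
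\[
\Psi=\Phi+b,\qquad f_i=x_i-\Psi(y_i),\qquad G(f)=(f_+)^m,\qquad\mathcal N=\sum_{i\le n}G(f_i),
\]
where $m\ge3$ is a fixed integer. By \eqref{eq:outside}, $f_i>0$ is possible only for $i\in J$. By \eqref{eq:Phi} and \eqref{eq:kappa},
\begin{equation}\label{eq:Psi}
\tfrac12\le\Psi'\le2,\qquad|\Psi''|\le\frac{C\kappa}\eta,\qquad|\Psi'(E)-1|\le C\kappa\Big(1+\frac{|E-y_i|}\eta\Big)\quad(i\in J).
\end{equation}
By \eqref{eq:short}, $\dd f_i=\sigma(1-\Psi'(y_i))\,\dd B_i+(I_i+V_i)\,\dd t$, where
\begin{align*}
I_i&=\sum_{j\le n,\,j\ne i}\big(K(x_i-x_j)-\Psi'(y_i)K(y_i-y_j)\big),\\
V_i&=\frac{\Theta^y(y_i)-\Theta^x(x_i)}\eta+(1-\Psi'(y_i))\frac{\pi(i-\frac12)-\Theta^y(y_i)}\eta+\ff-\frac{\Psi''(y_i)}\beta\\
&\quad+\sum_{n<j\le N}K(x_i-x_j)-\Psi'(y_i)\sum_{n<j\le M}K(y_i-y_j).
\end{align*}

Suppose that $f_i>0$. The last line is $O(N\eta^2h^6)=O(\kappa)$. Together with \eqref{eq:nu}, \eqref{eq:Tb} and \eqref{eq:Psi}, this shows that all terms of $V_i$ but the first are $O(\kappa\nu_i)=O(\nu_ib_0/(L\eta))$. Both $x_i$ and $\Phi(y_i)$ lie within $\eta$ of $\gamma_h(i)$, and $x_i-\Phi(y_i)\ge f_i+b_0$. So \eqref{eq:Ta} and \eqref{eq:Tc} give
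\begin{equation}\label{eq:V}
V_i\le-\frac{c\nu_i}\eta(f_i+b_0)\qquad\text{if }f_i>0 .
\end{equation}

\emph{Step 4: the interaction.} For $j<i\le n$ let
\[
a=x_i-x_j,\qquad a'=y_i-y_j,\qquad\tilde a=\Psi(y_i)-\Psi(y_j).
\]
These are positive at almost every time, and $f_i-f_j=a-\tilde a$. Write $G_i'=G'(f_i)$ and $G_i''=G''(f_i)$. Then $\sum_iG_i'I_i=\sum_{j<i}T_{ij}$, where
\[
T_{ij}=G_i'\big(K(a)-\Psi'(y_i)K(a')\big)-G_j'\big(K(a)-\Psi'(y_j)K(a')\big).
\]
This vanishes unless $i$ or $j$ lies in $J$.

Suppose first that $a'>\eta$. Since $K$ decreases and $G'$ increases, $(G_i'-G_j')(K(a)-K(\tilde a))\le0$. We may therefore replace $a$ by $\tilde a$ when bounding $T_{ij}$ from above. By \eqref{eq:Kbd} and \eqref{eq:Psi},
\[
T_{ij}\le C(G_i'+G_j')\,\frac{\kappa\eta}{(a')^2}.
\]

Suppose next that $a'\le\eta$. Then $|\Psi'-1|\le\eps_1:=C\kappa$ on $[y_j,y_i]$. Write
\[
T_{ij}=(G_i'-G_j')\big(K(a)-\Psi'(y_j)K(a')\big)-G_i'\big(\Psi'(y_i)-\Psi'(y_j)\big)K(a').
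\]
The second term is $O(G_i'\kappa/\eta)$. For the first there are three cases.
\begin{itemize}
\item If $a\ge(1+2\eps_1)a'$, then $f_i\ge f_j$. Since $aK(a)$ decreases, $K(a)\le K(a')/(1+2\eps_1)\le\Psi'(y_j)K(a')$. The term is thus nonpositive.
\item If $a\le(1-2\eps_1)a'$, then $f_i\le f_j$ and $K(a)\ge K(a')/(1-2\eps_1)\ge\Psi'(y_j)K(a')$. The term is again nonpositive.
\item Otherwise $|f_i-f_j|\le C\kappa a'$ and $|K(a)-\Psi'(y_j)K(a')|\le C\kappa/a'$. The term is at most $C\kappa^2(G_i''+G_j'')$.
\end{itemize}
None of these bounds deteriorates as the gaps $a,a'$ tend to zero. Summing with \eqref{eq:count},
\begin{equation}\label{eq:I}
\sum_iG_i'I_i\le C\sum_{i\in J}\frac{\nu_i}\eta\big(\kappa\eta\,G_i'+(\kappa\eta)^2G_i''\big).
\end{equation}

\emph{Step 5: conclusion.} The It\^o correction in $\dd\mathcal N$ is at most $C\kappa^2\sum_iG_i''$, which is dominated by the right side of \eqref{eq:I}. Recall that $\kappa\eta=b_0/L$. By \eqref{eq:V}, \eqref{eq:I} and Young's inequality, the drift of $\mathcal N$ is at most
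\[
\sum_{i\in J}\frac{\nu_i}\eta\Big(-c\,(f_i+b_0)G_i'+C(b_0/L)^2G_i''\Big)\le-\frac cL\,\mathcal N+C_mN^2(b_0/L)^m .
\]
Here we used $L^{-1}\le\nu_i/\eta\le N$. On $\{\tau>-N\}$ we have $\mathcal N(-N)\le N^{C_m}$. Applying optional stopping to $\e^{ct/L}\mathcal N(t)$ gives
\[
\ee\big[\mathcal N(0)\mathbf 1_{\{\tau\ge0\}}\big]\le N^{C_m}\e^{-cN/L}+C_mN^3(b_0/L)^m .
\]
Since $b_0\ge N^{-1}$, Markov's inequality yields $\pp[f_{i_*}(0)>b_0,\ \tau\ge0]\le C_mN^3L^{-m}$. As $m$ is arbitrary, w.o.p.
\[
x_{i_*}(0)-\Phi(y_{i_*}(0))\le b_0+b(y_{i_*}(0))\le3b_0 .
\]
The lower bound $-3b_0$ follows from the same argument with $\Psi=\Phi-b$ and $G(f)=((-f)_+)^m$. Indeed $G$ is still convex, Step 4 holds with $|G_i'|$ in the error terms, and \eqref{eq:V} becomes $V_i\ge c\nu_i\eta^{-1}(|f_i|+b_0)$ for $f_i<0$. By \eqref{eq:uPhi} we conclude that $|u_{i_*}(0)|\prec b_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

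Let $j$ be the smallest integer with $L^j\ge h^{-2}$; it depends only on $\delta$. Rigidity gives $(H_{L^j})$. After $j-6$ applications of Proposition \ref{prop:bar} we obtain $(H_{L^6})$, so that $|u_i|\prec L^9h^2i^{1/3}$. Since $\delta>0$ can be taken arbitrarily small, the theorem follows. \qed

\section{Convergence of the laws}\label{sec:law}

In this section $L=N^\delta$ with $0<\delta\le10^{-3}$, and $1\le k\le L$. For $f\in\mathcal X_k$ and $a\in\rr$, we write $f+a$ for the result of adding the constant $a$ to every curve.

\subsection{Smoothness under translations}

\begin{lem}\label{lem:smooth}
Let $X$ be $X^{(N)}$ or $X^{(2N)}$, and let $F:\mathcal X_k\to[-1,1]$ be measurable. There is an analytic function $\mathcal A$ on the disc $|a|<L^{-50}$, bounded by $C$, such that $\mathcal A(0)=\ee F(X)$ and
\[
|\ee F(X-a)-\mathcal A(a)|\le N^{-1}
\]
for real $a$ in this disc and $N\ge N_0(\beta,\delta)$.
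\end{lem}

\begin{proof}
We treat $x=x^{(N)}$; the proof for $2N$ is the same. Let $k_1=2\lceil L\rceil$, $N_1=\lceil L^9\rceil$ and $t_l=lN_1^{-5}$ for $l\in\mathbb Z$. Apply Theorem \ref{thm:sharp} to the sizes $N$ and $N_1$, and Lemma \ref{lem:cont} to the size $N_1$. This shows that w.o.p.
\begin{equation}\label{eq:mod}
|x_i(t)-x_i(t')|\le L^{-2}\qquad\text{for }i\le k_1,\ |t|\le k+2,\ |t-t'|\le2N_1^{-5}.
\end{equation}

For each $l$ with $|t_l|\le k+1$, let $j_l$ be the first index in $[k,k_1-1]$ that maximizes the gap $x_{j+1}-x_j$ at time $t_{l-1}$. By rigidity this gap is w.o.p.\ at least $cL^{-1/3}$. Let $\chi_l$ be the piecewise linear hat function supported on $[t_{l-1},t_{l+1}]$ with $\chi_l(t_l)=1$, and set
\[
\psi_i(t)=\sum_{|t_l|\le k+1}\chi_l(t)\,\mathbf 1_{\{i\le j_l\}} .
\]
This process is adapted and takes values in $[0,1]$, with $|\dot\psi_i|\le CL^{45}$. It vanishes if $i\ge k_1$ or $t\le-k-2$. It equals $1$ if $i\le k$ and $|t|\le k$.

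Let $\tau$ be the first time $t\ge-k-2$ at which one of the following occurs, or $k+2$ if that is earlier:
\begin{itemize}
\item $x_{j_l+1}(t)-x_{j_l}(t)\le L^{-1}$ for some $l$ with $t\in[t_{l-1},t_{l+1}]$;
\item $x_j(t)-x_{k_1}(t)\le cj^{2/3}$ for some $j\ge2k_1$, where $c$ is a small constant.
\end{itemize}
By \eqref{eq:mod} and rigidity, $\tau=k+2$ w.o.p.

Before $\tau$, $\psi_i\ne\psi_j$ implies $|x_i-x_j|\ge L^{-1}$. So for real $|a|<L^{-50}$ the configuration $\tilde x=x+a\psi$ is ordered up to time $\tau$. It solves \eqref{eq:dbm} with noise $\tilde B_i=B_i+\int\mathfrak b_i\,\dd t$, where
\[
\sigma\mathfrak b_i=a\dot\psi_i+\frac{ah\psi_i}2+\sum_{j:\,\psi_j\ne\psi_i}\Big(\frac1{x_i-x_j}-\frac1{x_i-x_j+a(\psi_i-\psi_j)}\Big).
\]
After $\tau$, set $\mathfrak b_i=0$ and continue $\tilde x$ as the solution driven by $\tilde B$.

The $\mathfrak b_i$ are analytic in $a$ on the disc. They satisfy $|\mathfrak b_i|\le C|a|L^{45}$ for $i\le2k_1$, and $|\mathfrak b_i|\le C|a|Li^{-4/3}$ otherwise. Hence $\sum_i\int|\mathfrak b_i|^2\,\dd t\le C|a|^2L^{92}\le1$. It follows that
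\[
\mathcal J_a=\exp\Big(-\sum_i\int\mathfrak b_i\,\dd B_i-\frac12\sum_i\int\mathfrak b_i^2\,\dd t\Big)
\]
is an analytic function of $a$ with values in $L^2(\pp)$, and $\ee|\mathcal J_a|^2\le C$. Put $\mathcal A(a)=\ee[F(X)\mathcal J_a]$.

For real $a$, Girsanov's theorem and uniqueness for \eqref{eq:dbm} show that $\tilde x$ under $\mathcal J_a\pp$ has the law of $x$ under $\pp$. Thus $\ee F(X-a)=\ee[F(\tilde X-a)\mathcal J_a]$, where $\tilde X$ is built from $\tilde x$. On $\{\tau=k+2\}$ we have $\tilde X-a=X$. The Cauchy--Schwarz inequality bounds the contribution of the complement by $C\pp[\tau<k+2]^{1/2}\le N^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}

Let $F:\mathcal X_k\to[-1,1]$ be either $1$-Lipschitz, or a continuous function of one coordinate $f_i(0)$. We first show that
\begin{equation}\label{eq:step}
|\ee F(X^{(N)})-\ee F(X^{(2N)})|\le L^{105}h^2 .
\end{equation}

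Choose a smooth function $\chi$ supported in $[-1,1]$, with integral $1$ and with vanishing moments of orders $1,\dots,\lceil1/\delta\rceil$. Put
\[
F_*(f)=\int F(f-L^{-51}a)\chi(a)\,\dd a,\qquad\partial F_*(f)=\frac{\dd}{\dd a}F_*(f+a)\Big|_{a=0}.
\]
By Lemma \ref{lem:smooth} and the Taylor expansion of $\mathcal A$, replacing $F$ by $F_*$ changes each expectation in \eqref{eq:step} by $O(N^{-1})$. For both types of $F$, the functions $F_*$ and $\partial F_*$ are bounded and Lipschitz, with constants at most $\mathcal L=CL^{102}$.

Let $Z=Z_N(0)-Z_{2N}(0)$. By Theorem \ref{thm:two}, \eqref{eq:Gamma} and the bound on $\dot Z_N$,
\[
\|X^{(2N)}-(X^{(N)}-Z)\|_\infty\prec L^{4/3}h^2 .
\]
Since $\ee Z^2\le Ch^2$, Taylor's formula gives
\[
\ee F_*(X^{(2N)})=\ee F_*(X^{(N)})-\ee\big[Z\,\partial F_*(X^{(N)})\big]+O(\mathcal LL^2h^2).
\]

To bound the middle term, write $Z=\sigma\sum_i\int_{-\infty}^0\Delta_i(-u)\,\dd B_i(u)$, where $\Delta_i=g_i^h-g_i^{h'}$ and $M=2N$. Let $X^{(N),s}$ be obtained from $X^{(N)}$ by adding the drift $s\sigma\Delta_i(-u)\mathbf 1_{\{u\le0\}}$ to each $B_i$. By the Cameron--Martin theorem,
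\[
\ee\,\partial F_*(X^{(N),s})=\ee\big[\partial F_*(X^{(N)})\,\e^{sZ-s^2\ee Z^2/2}\big].
\]
Apply Lemma \ref{lem:contr} to solutions started from a common configuration at time $-T$, and let $T\to\infty$. With \eqref{eq:ker2} this gives
\[
\|X^{(N),s}-X^{(N)}\|_\infty\le|s|\sigma^2\int_0^\infty\sup_i|\Delta_i(u)|\,\dd u\le C|s|h^2\log N .
\]
Differentiating at $s=0$, we obtain $|\ee[Z\,\partial F_*(X^{(N)})]|\le C\mathcal Lh^2\log N$. This proves \eqref{eq:step}.

Now fix $k=\lfloor N^\delta\rfloor$, apply \eqref{eq:step} to the sizes $2^jN$, and sum over $j\ge0$. By Theorem \ref{thm:main}, $\ee F(X^{(2^jN)})\to\ee F(X^{(\infty)})$. This gives both upper bounds, since continuous test functions determine the total variation distance on $\rr$. The estimate \eqref{eq:tw} is the case $i=1$, because $\mu_N$ and $-\mu_1$ have the same law.

For the lower bound take $F(f)=\min\{1,|f_k(0)-f_1(0)|/k\}$. By \eqref{eq:main} and \eqref{eq:Gamma}, w.o.p.
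\[
\big(x_k^{(N)}(0)-x_1^{(N)}(0)\big)-\big(\lambda_k(0)-\lambda_1(0)\big)\ge ck^{4/3}h^2 .
\]
Both differences in parentheses are w.o.p.\ less than $k$, by rigidity. Hence
\[
\ee F(X^{(N)})-\ee F(X^{(\infty)})\ge ck^{1/3}h^2-N^{-1}\ge N^{-2/3}.
\]
This function $F$ is invariant under translations, so the bound holds for any centering. \qed

\appendix

\section{Estimates for the Gaussian correction}

\begin{proof}[Proof of Lemma \ref{lem:ker}]
On a disc of radius $2cR$ about $s$, with $c$ small, we have $|v_i^2+s'^2/4|\asymp R^2$. Thus $|g_i^0|\le CR^{-3}$ there. By Cauchy's estimate this proves \eqref{eq:ker1} for $i>N$, where $g_i^h=0$ and $hR\ge1$.

Let $i\le N$ and put $P(s')=\gamma_h(i)+2h^{-2}(\cosh(hs'/2)-1)$. Suppose that $s\le1/h$, so that $R\le C/h$. Then $P(s)\asymp R^2$, and $|P'|\le CR$ on the disc, so $|P|\asymp R^2$ there. Moreover
\[
P(s')=v_i^2+s'^2/4+O(h^2R^4),\qquad2h^{-1}\sinh(hs'/2)=s'+O(h^2R^3).
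\]
Hence $|g_i^h-g_i^0|\le Ch^2/R$ on the disc. If instead $s\ge1/h$, then $R\asymp s$, and $|P|\asymp h^{-2}\e^{hs/2}$ on a disc of radius $2c/h$. So $|g_i^h|\le Ch^3\e^{-hs/2}$ there. In both cases Cauchy's estimate gives \eqref{eq:ker1}.

The first bound in \eqref{eq:ker2} follows from \eqref{eq:ker1} with $j=0$ when $s\ge v_i$. When $s\le v_i$, use $j=1$ and $g_i^h(0)=g_i^0(0)=0$. The second bound follows from $\sup_i|g_i^h-g_i^0|\le C\min\{h^2/(1+s),s^{-3}\}$.

For any $\phi\ge0$ we have $\sum_i\int_0^\infty\phi(s+v_i)\,\dd s\le C\int_1^\infty\phi(R)R^3\,\dd R$. So \eqref{eq:ker1} gives $\ee Z_N(t)^2\le Ch^2$. The kernels vanish at $s=0$. By the stochastic Fubini theorem, $Z_N$ is therefore a primitive of the stationary Gaussian process $\dot Z_N$ with kernels $\partial(g_i^h-g_i^0)$. By \eqref{eq:ker1} with $j=1,2$,
\[
\ee\dot Z_N(t)^2\le Ch^4\log N,\qquad\ee|\dot Z_N(t)-\dot Z_N(t')|^2\le C|t-t'|\quad\text{for }|t-t'|\le1 .
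\]
By Kolmogorov's criterion, $\dot Z_N$ has a version whose $1/4$-H\"older seminorm on unit intervals has all moments bounded uniformly in $N$. The supremum bounds follow from Gaussian tail estimates on a fine grid.

Finally, let $\mathsf g^1(s,\alpha)$ and $\mathsf g^0(s,\alpha)$ be given by the formulas for $g^h_i(s)$ and $g^0_i(s)$ with $h=N=1$ and a real index $\alpha>0$. Then $g_i^h(s)=h^3\mathsf g^1(hs,i/N)$ and $g_i^0(s)=h^3\mathsf g^0(hs,i/N)$. Dominated convergence, justified by \eqref{eq:ker1}, gives $h^{-2}\ee Z_N(0)^2\to\mathfrak v/\beta$, where
\[
\mathfrak v=2\int_0^\infty\!\!\int_0^\infty(\mathsf g^1-\mathsf g^0)^2\,\dd s\,\dd\alpha<\infty .
\]
This constant is positive because $\mathsf g^1=0<\mathsf g^0$ for $\alpha>1$ and $s>0$.
\end{proof}

\section{Continuity in time}

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Let $x=x^{(N)}$, $a=x(0)$ and $Q(t)=\|x(t)-a\|_2^2$. By It\^o's formula, $Q$ has martingale part $2\sigma\sum_i\int(x_i-a_i)\,\dd B_i$ and drift
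\[
N\sigma^2+2\sum_{j<i}\Big(1-\frac{a_i-a_j}{x_i-x_j}\Big)+\sum_i(x_i-a_i)\Big(\frac2h-hx_i\Big).
\]
The fractions $(a_i-a_j)/(x_i-x_j)$ are nonnegative, and $\|a\|_\infty\le5h^{-2}$ w.o.p. On this event, and until $Q$ reaches $1$, the drift is at most $CN^2$ and the quadratic variation grows at a bounded rate. The exponential martingale inequality gives
\[
\sup_{0\le t\le3N^{-A}}Q(t)\prec N^{2-A}+N^{-A/2}\le2N^{-A/2}.
\]
The lemma follows by stationarity and a union bound over a grid of mesh $N^{-A}$.
\end{proof}

\end{document}
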